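\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Hn{\mathbb{H}^n}
\def\D{\mathcal{D}}
\def\Cs{\mathcal{C}}
\def\He{\mathsf{H}}
\def\Lv{\mathsf{L}}
\def\e{\epsilon}
\def\pa{\partial}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{problem}{Problem}
\newtheorem{step}{Step}
\allowdisplaybreaks

\begin{document}
\title{\bf Liouville type theorems for CR covariant equations\\ of all orders below the homogeneous dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\noindent\small{\bf Abstract:}
Let $Q=2n+2$, $0<2\gamma<Q$ and $p=\frac{Q+2\gamma}{Q-2\gamma}$. We classify the positive continuous solutions of
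$$u(\xi)=\int_{\Hn}|\eta^{-1}\xi|^{2\gamma-Q}u(\eta)^q\,d\eta$$
on the Heisenberg group. For $q=p$ they are the Frank--Lieb bubbles, and for $1<q<p$ there are none. No symmetry, decay or finite energy is assumed. The same result follows for the CR GJMS equations of every order below $Q$. On the CR sphere we prove that the linearly perturbed equation $P_\gamma u=\e u+u^p$, where $P_\gamma1=1$, has only the constant positive solution for every $\e\in(0,1)$. The method of moving planes is replaced by a continuity argument for plurisubharmonic extensions of the solution.
}

\medskip
{{\bf 2020 MSC:} 35B53, 35R03 (32V20, 45G10)}

\section{Introduction}

The Yamabe problem and its higher order versions rest on Liouville type theorems for the model equations. On $\R^n$, the positive solutions of the critical second order equation were classified by Caffarelli, Gidas and Spruck \cite{CGS}, and subcritical solutions were excluded by Gidas and Spruck \cite{GS}. Moving planes and moving spheres extend both results to every order below the dimension \cite{Lin,WX,CLO,YYLi}. On the sphere one expects a linear perturbation, which breaks the conformal invariance, to leave only constant solutions. Hang and Yang \cite{HY} conjectured this for small perturbations of the Paneitz equation on $S^3$. S. Zhang \cite{Zhang} proved the conjecture, and Hyder and Ng\^o \cite{HN} treated other GJMS operators. These proofs again use moving planes.

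We study the same questions in CR geometry. Let $n\geq1$, $N=n+1$ and $Q=2N$. Let $B$ be the unit ball of $\C^N$ and $S=S^{2n+1}$ its boundary, with normalized measures $dv$ and $d\sigma$. Throughout the paper
\[
0<\gamma<N,\qquad \alpha=\frac{N-\gamma}{2},\qquad \beta=\frac{N+\gamma}{2},\qquad p=\frac\beta\alpha=\frac{Q+2\gamma}{Q-2\gamma}.
\]
The CR covariant operator $P_\gamma$ of order $2\gamma$ on $S$, normalized by $P_\gamma1=1$, multiplies spherical harmonics of bidegree $(j,k)$ by
\begin{equation}\label{eig}
\frac{(\beta)_j(\beta)_k}{(\alpha)_j(\alpha)_k},\qquad (a)_j=a(a+1)\cdots(a+j-1).
\end{equation}
Its inverse is
\begin{equation}\label{defK}
Kf(z)=c_0\int_S|1-z\cdot\bar\eta|^{-2\alpha}f(\eta)\,d\sigma(\eta),\qquad c_0=\frac{\Gamma(\beta)^2}{\Gamma(\gamma)\Gamma(N)};
\end{equation}
see \cite{BFM,FL}. Up to constants, $P_1$ is the CR Yamabe operator and $P_2,\dots,P_n$ are the higher CR GJMS operators \cite{GG}.

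The Heisenberg group is $\Hn=\C^n\times\R$, with product $(z,t)(z',t')=(z+z',t+t'+2\im z\cdot\bar z')$, norm $|(z,t)|=(|z|^4+t^2)^{1/4}$ and dilations $\delta_r(z,t)=(rz,r^2t)$. The Cayley transform takes $P_\gamma u=u^p$ to the case $q=p$ of
\begin{equation}\label{IE}
u(\xi)=\int_{\Hn}\frac{u(\eta)^q}{|\eta^{-1}\xi|^{Q-2\gamma}}\,d\eta\qquad\text{on }\Hn.
\end{equation}
For $q=p$ and a suitable constant $C_{n,\gamma}$, this equation has the solutions
\begin{equation}\label{bubble}
r^{2\alpha}u_0(\delta_r(\xi_0^{-1}\xi)),\qquad u_0(z,t)=C_{n,\gamma}\big((1+|z|^2)^2+t^2\big)^{-\alpha},\qquad r>0,\ \xi_0\in\Hn,
\end{equation}
which we call bubbles. It is the Euler--Lagrange equation of the Hardy--Littlewood--Sobolev inequality on $\Hn$, and Frank and Lieb \cite{FL} proved that all optimizers come from bubbles. Their proof uses the second variation, so it does not apply to other solutions. This leaves the following question.

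\begin{problem}
Are the bubbles the only positive solutions of \eqref{IE} with $1<q\leq p$? Does the analogue of the Hang--Yang conjecture hold for $P_\gamma$ on $S$?
\end{problem}

The case $\gamma=1$ is understood. Jerison and Lee \cite{JL} classified the solutions of finite energy by a divergence identity. Identities of that type led to the subcritical theorem of Ma and Ou \cite{MO} and to rigidity theorems on closed CR manifolds \cite{Wang,MOW}. The energy assumption was removed for $n=1$ by Catino, Li, Monticelli and Roncoroni \cite{CLMR}. For $n\geq2$ it was weakened in \cite{CLMR,FV}, and removed in 2026 by J. Li \cite{JLi} and by Li, Liu and Ma \cite{LLM}.

For $\gamma\neq1$ we know of no analogue of the Jerison--Lee identity. Moving planes meet a basic obstacle. Their integral form needs an isometric involution $\iota$ exchanging the two sides of a hypersurface, with $d(\xi,\eta)\leq d(\xi,\iota\eta)$ whenever $\xi,\eta$ lie on the same side. Letting $\xi$ and $\iota\eta$ tend to one point of the hypersurface, we see that $\iota$ must fix the hypersurface pointwise. No nontrivial isometry of $\Hn$ does so. Moving planes do work for cylindrically symmetric solutions \cite{BP,GV,CT}. Local rigidity of the fractional bubbles is studied in \cite{LRSZ}.

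Prajapat and Varghese \cite{PV} have stated a classification and a subcritical nonexistence theorem for \eqref{IE} without symmetry, based on a moving plane argument. We have not verified that argument and do not use it. The later literature credits even the case $\gamma=1$, $n\geq2$ to \cite{JLi,LLM}; see \cite{QTW}.

The purpose of this paper is to answer both questions for all $n$ and all $\gamma\in(0,N)$ by a method which uses no reflections. We begin with the sphere.

\begin{thm}\label{thm1}
Let $u$ be a positive smooth function on $S$.
\begin{itemize}
\item[(1)] If $P_\gamma u=u^p$, then $u(\zeta)=(1-|b|^2)^{\alpha}|1-\zeta\cdot\bar b|^{-2\alpha}$ for some $b\in B$.
\item[(2)] If $P_\gamma u=\sum_{i=1}^k c_iu^{q_i}$, where $c_i>0$, $0\leq q_i\leq p$ and $\min_i q_i<p$, then $u$ is constant.
\end{itemize}
In particular, for $0<\e<1$ and $1<q\leq p$, the only positive smooth solution of $P_\gamma u=\e u+u^q$ is $u=(1-\e)^{1/(q-1)}$.
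\end{thm}

The same method, with horoballs in place of balls, gives the Gidas--Spruck theorem on $\Hn$.

\begin{thm}\label{thm2}
If $1<q<p$, then \eqref{IE} has no positive continuous solution.
\end{thm}

Our main result is the Caffarelli--Gidas--Spruck theorem on $\Hn$, with no assumption at infinity.

\begin{thm}\label{thm3}
If $q=p$, then every positive continuous solution of \eqref{IE} is one of the bubbles \eqref{bubble}.
\end{thm}

Let $\mathcal L=-\frac14\sum_j\big((\pa_{x_j}+2y_j\pa_t)^2+(\pa_{y_j}-2x_j\pa_t)^2\big)$. The CR GJMS operator of order $2k$ on $\Hn$ is $\mathcal L_k=\prod_{j=1}^k\big(\mathcal L+i(k+1-2j)\pa_t\big)$.

\begin{cor}\label{cor}
Let $1\leq k\leq n$ and $1<q\leq\frac{Q+2k}{Q-2k}$. Suppose that $0\leq u\in C^{2k}(\Hn)$ solves $\mathcal L_ku=u^q$ and $u\not\equiv0$. Then $q=\frac{Q+2k}{Q-2k}$, and $u$ is a fixed multiple of a bubble with $\gamma=k$.
\end{cor}

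Orders $2\gamma\geq Q$, where the critical nonlinearity is exponential or a negative power, are not treated here.

The idea of the proof is as follows. Bubbles are indexed by the points of $B$. A positive superposition of bubbles whose indices lie in a given ball or horoball extends to $B$, and the extension satisfies two linear differential inequalities. We show that these inequalities are preserved by the power $U\mapsto U^p$ and by a positive integral operator which extends $K$ to $B$. We then shrink the ball or horoball as far as possible, as one would move a plane. The process can stop only at a single bubble.

We use the homogeneous coordinates of the flat ambient construction, as in \cite{GG}. Formula \eqref{defK} with $z\in B$ solves the extension problem of \cite{FGMT}. Our operator differs from it by an interior term.

The paper is organized as follows. Section \ref{sec2} introduces the integral operator and the classes of extensions. Theorem \ref{thm1} is proved in Section \ref{sec3}. Section \ref{sec4} contains compactness properties of entire solutions. Theorems \ref{thm2} and \ref{thm3} are proved in Sections \ref{sec5} and \ref{sec6}.

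\section{An associated integral operator in the ball}\label{sec2}

On $\C^{1+N}$ put $[Z,Y]=Z_0\bar Y_0-\sum_{j=1}^NZ_j\bar Y_j$ and $\rho(Z)=[Z,Z]$. We identify $z\in\bar B$ with $(1,z)$, so that $[z,y]=1-z\cdot\bar y$ and $\rho(z)=1-|z|^2$. To give a function $U$ on $B$ or $S$ \emph{weight} $a$ means to extend it to the corresponding cone by $U(\lambda Z)=|\lambda|^{-2a}U(Z)$, $\lambda\in\C\setminus\{0\}$. The group $U(1,N)$ acts on functions of a given weight by composition. By the formulas for the Jacobians of automorphisms of the ball, $\int_S\cdot\,d\sigma$ is invariant on weight $N$, and $\int_B\cdot\,dv$ is invariant on weight $N+1$.

For $U$ of weight $a$, define the Hermitian matrix
\[
\He_aU=\frac1{a^2}\Big(\frac{\pa^2U}{\pa Z_i\pa\bar Z_j}\Big)_{0\leq i,j\leq N}.
\]
Its entries have weight $a+1$. On $Z_0=1$, the derivative $\pa/\pa Z_0$ acts as $-(a+\mathcal R)$, where $\mathcal R=\sum z_j\pa_{z_j}$. We write $\Delta=\sum\pa_{z_j}\pa_{\bar z_j}$, $M[X]=\sum M_{ij}X_i\bar X_j$ and $\omega\cdot Z=\sum\omega_iZ_i$. For $b\in B$ let $k_b^a=|[\,\cdot\,,b]|^{-2a}$. Then
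\begin{equation}\label{Hk}
\He_ak_b^a=k_b^{a+1}\,\omega_b\omega_b^*,\qquad \omega_b=(1,-\bar b).
\end{equation}

Let $\Phi(x)={}_2F_1(\alpha+1,\alpha+1;2;x)$. This function is increasing on $[0,1)$, and $\Phi\geq1$. For $z\in B$ we define
\[
\mathcal Gg(z)=\frac{c_0}{N}\int_B|[z,y]|^{-2\alpha-2}\,\Phi\Big(\frac{\rho(z)\rho(y)}{|[z,y]|^2}\Big)g(y)\,dv(y)
\]
and, with $Kf(z)$ given by \eqref{defK},
\begin{equation}\label{defT}
Tf=Kf+\alpha^2\rho\,\mathcal Gf,\qquad T'g=\beta^2\mathcal G(\rho g).
\end{equation}
Both operators have positive kernels. Since $\alpha+\beta=N$, counting weights shows that $K$ and $T$ commute with $U(1,N)$ as maps from weight $\beta$ to weight $\alpha$. Likewise $T'$ commutes with $U(1,N)$ as a map from weight $\beta+1$ to weight $\alpha+1$.

\begin{prop}\label{propT}
The following hold.
\begin{itemize}
\item[(1)] $Tk_b^\beta=\rho(b)^{-\gamma}k_b^\alpha$ and $T'k_b^{\beta+1}=\rho(b)^{-\gamma}k_b^{\alpha+1}$. In particular $T1=T'1=1$.
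\item[(2)] If $f\in C(\bar B)$, then $Tf$ extends continuously to $\bar B$, and $Tf=Kf$ on $S$.
\item[(3)] If $f$ is Lipschitz on $\bar B$ and all $f_{z_j\bar z_k}$ are bounded, then in the sense of distributions in $B$,
\begin{equation}\label{comm}
\He_\alpha(Tf)=T'(\He_\beta f).
\end{equation}
\end{itemize}
\end{prop}

\begin{proof}
By invariance it suffices to check (1) at $z=0$. For $\mu\geq N$, termwise integration and Gauss's summation formula give
\begin{align*}
1+\alpha^2\int_0^1t^{\mu-1}\Phi(1-t)\,dt&={}_2F_1(\alpha,\alpha;\mu;1)=\frac{\Gamma(\mu)\Gamma(\mu-2\alpha)}{\Gamma(\mu-\alpha)^2},\\
\int_0^1t^{\mu-1}(1-t)\Phi(1-t)\,dt&=\frac{{}_2F_1(\alpha+1,\alpha+1;\mu+2;1)}{\mu(\mu+1)}=\frac{\Gamma(\mu)\Gamma(\mu-2\alpha)}{\Gamma(\mu+1-\alpha)^2}.
\end{align*}
We take $\mu=N+m$ and use $dv=Nt^{N-1}dt\,d\sigma$ with $t=|y|^2$. This gives
\[
T(|y|^{2m})(0)=\frac{(N)_m(\gamma)_m}{(\beta)_m^2},\qquad T'(|y|^{2m})(0)=\frac{(N)_m(\gamma)_m}{(\beta+1)_m^2}.
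\]
The average of $k_b^a$ over the sphere $|y|=r$ is $\sum_m\frac{(a)_m^2}{m!(N)_m}r^{2m}|b|^{2m}$. Hence $Tk_b^\beta(0)$ and $T'k_b^{\beta+1}(0)$ both equal $\sum_m\frac{(\gamma)_m}{m!}|b|^{2m}=\rho(b)^{-\gamma}$. This proves (1).

The span of the functions $k_b^\beta$ is dense in $C^2(\bar B)$, because their derivatives in $b,\bar b$ at $b=0$ give all monomials. By invariance and $K1=1$ on $S$, we have $Kk_b^\beta=\rho(b)^{-\gamma}k_b^\alpha$ on $S$. Thus (2) holds on this span, and so does \eqref{comm}, by (1) and \eqref{Hk}. The operators $K$, $T$ and $T'$ do not increase the supremum norm. Therefore (2) holds in general, and (3) holds for $f\in C^2(\bar B)$.

For $f$ as in (3), dilation and mollification give $f_k\in C^2(\bar B)$ with $f_k\to f$ uniformly and $\He_\beta f_k\to\He_\beta f$ weakly-$*$ in $L^\infty$. The kernel of $T'$ is integrable in $y$. So $T'\He_\beta f_k\to T'\He_\beta f$ pointwise and boundedly, and \eqref{comm} follows.
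\end{proof}

Now fix a vector $V\in\C^{1+N}$. For $s\geq0$ define the linear functional
\[
\Lambda_s(M)=M_{00}-\sum_{j=1}^NM_{jj}-sM[V].
\]
Let $\Cs_s$ be the set of positive continuous functions $U$ on $B$, of weight $\alpha$, such that in the sense of distributions
\begin{equation}\label{class}
\He_\alpha U\geq0\qquad\text{and}\qquad\Lambda_s(\He_\alpha U)\geq0.
\end{equation}
These sets are convex cones, and they decrease as $s$ increases. By \eqref{Hk}, $k_b^\alpha\in\Cs_s$ if and only if $\rho(b)\geq s|[V,b]|^2$. For $0<s<1$ and $V=(1,0)$ this condition describes a ball. For $s>0$ and a null vector $V$ it describes a horoball.

\begin{lem}\label{calc}
Let $U=e^{\alpha\ell}\in\Cs_s$. Then $U\in W^{2,r}_{loc}(B)$ for all $r<\infty$. Put
\[
m=-\Big(\frac{\pa\ell}{\pa Z_i}\Big),\qquad \Lv=\Big(\frac{\pa^2\ell}{\pa Z_i\pa\bar Z_j}\Big),\qquad \Xi=\Lambda_s(mm^*).
\]
Almost everywhere in $B$ we have $\Lv\geq0$ and
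\begin{equation}\label{key}
0\leq\rho\,\Delta\ell\leq-\Lambda_s(\Lv)\leq\alpha\,\Xi.
\end{equation}
Consequently
\begin{equation}\label{power}
\He_\beta(U^p)\geq0,\qquad\Lambda_s(\He_\beta U^p)\geq\Big(1-\frac1p\Big)U^p\,\Xi\geq0.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{class}, $U$ is plurisubharmonic and $\Delta U\leq(\alpha+\mathcal R)(\alpha+\bar{\mathcal R})U$. Since $\mathcal R\bar{\mathcal R}U\leq|z|^2\Delta U$, we get $0\leq\rho\Delta U\leq C(U+|\nabla U|)$. The regularity follows by elliptic bootstrapping.

Homogeneity gives $m\cdot Z=1$ and $\sum_iZ_i\Lv_{ij}=0$. For every $a>0$,
\begin{equation}\label{Hexp}
\He_a(e^{a\ell})=e^{a\ell}\Big(mm^*+\frac1a\Lv\Big).
\end{equation}
Evaluating this with $a=\alpha$ on $X-(m\cdot X)Z$ gives $\Lv[X]\geq0$. So $\Lv$ is a sum of matrices $\omega\omega^*$ with $\omega\cdot Z=0$. For such $\omega=(\omega_0,\omega')$ we have $|\omega_0|\leq|z||\omega'|$, and hence
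\begin{equation}\label{neg}
\Lambda_s(\omega\omega^*)\leq-\rho(z)|\omega'|^2<0\qquad\text{if }\omega\cdot Z=0,\ \omega\neq0.
\end{equation}
This proves the first two inequalities in \eqref{key}. The last is the second condition in \eqref{class}. Finally \eqref{power} follows from \eqref{key} and \eqref{Hexp} with $a=\beta$.
\end{proof}

The gain $\Xi$ in \eqref{power} vanishes identically only in one case.

\begin{lem}\label{rigid}
Let $U_k\in\Cs_{s_k}$, where $s_k\to s$ and $U_k\to U>0$ locally uniformly in $B$. If the corresponding functions $\Xi_k$ tend to $0$ in $L^1_{loc}(B)$, then $U=|[\,\cdot\,,Y]|^{-2\alpha}$ for a vector $Y$ with $[Y,Y]=s|[V,Y]|^2$.
\end{lem}

\begin{proof}
On $Z_0=1$ we have $m=(1+\mathcal R\ell,-\pa_z\ell)$. So $\Xi_k\geq0$ gives $|\pa_z\ell_k|\leq(1-|z|)^{-1}$, and then \eqref{key} bounds $\Delta\ell_k$ locally. Hence $\ell_k\to\ell$ in $C^1_{loc}$, and $U\in\Cs_s$ has $\Xi\equiv0$. By \eqref{key}, $\Lv=0$. This says that $m$ is holomorphic.

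Polarizing $\Xi\equiv0$, we get $\Lambda_s(m(z)m(y)^*)=0$ for all $z,y\in B$. So $\Lambda_s(\omega\omega^*)=0$ for every $\omega$ in the span of the values of $m$. By \eqref{neg} this span meets a hyperplane only at $0$, so it is a line $\C\omega$. Then $m=\omega/(\omega\cdot Z)$, and after rescaling $\omega$ we have $U=|\omega\cdot Z|^{-2\alpha}$. Write $\omega\cdot Z=[Z,Y]$. The equation $\Lambda_s(\omega\omega^*)=0$ is the stated condition on $Y$.
\end{proof}

The next lemma will start the continuity argument.

\begin{lem}\label{seed}
There is $c>0$ with the following property. If $\psi\geq0$ and $\|\psi\|_{C^2(S)}\leq M$, then $K(1+\psi)|_S$ has a positive extension $E\in C^2(\bar B)$ with
\[
\He_\alpha E\geq0,\qquad\Lambda_0(\He_\alpha E)\geq c,\qquad\|E\|_{C^2(\bar B)}\leq C_M.
\]
For fixed $M$, the function $E$ depends continuously on $\psi$.
\end{lem}

\begin{proof}
Let $J=1-\tau\rho$ with $\tau>0$ small. Then $\log J$ is strictly plurisubharmonic on $\bar B$, so $\He_\alpha J>0$ by \eqref{Hexp}. Also $\Lambda_0(\He_\alpha J)\geq\frac12$.

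For $0<t<1$, the function $F_t(z)=K\psi(tz)$ is a nonnegative superposition of the $k_{t\eta}^\alpha$, $\eta\in S$. By \eqref{Hk}, $\He_\alpha F_t\geq0$ and $\Lambda_0(\He_\alpha F_t)\geq0$. On $S$, the difference $e_t=K\psi-F_t$ is obtained from $\psi$ by a $U(N)$-invariant kernel. The $L^1$ norm of this kernel tends to $0$ as $t\to1$, by dominated convergence. Hence $\|e_t\|_{C^2(S)}\leq o(1)M$. Extend $e_t$ by a fixed bounded linear operator $C^2(S)\to C^2(\bar B)$, and take $E=J+F_t+e_t$ with $t=t(M)$ close to $1$.
\end{proof}

\section{Rigidity on the sphere: proof of Theorem \ref{thm1}}\label{sec3}

We treat both parts together, and write the equation as $u=K(g(u))$ with $g(u)=\sum c_iu^{q_i}$. Take $V=(1,0)$. An extension of $u$ means a function in $C(\bar B)$ which equals $u$ on $S$. Let
\[
s_*=\sup\{s:\ u\text{ has an extension in }\Cs_s\}.
\]
Lemma \ref{seed}, applied with $1+\psi=g(u)/\min g(u)$, shows that $s_*>0$. For $U\in\Cs_s$ we have
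\[
0\leq\Xi=(1-s)|1+\mathcal R\ell|^2-|\pa_z\ell|^2.
\]
This forces $s\leq1$, and so $s_*\leq1$. For $s>0$ it gives, together with \eqref{key},
\begin{equation}\label{ballest}
|\pa_z\ell|\leq\frac{\sqrt{1-s}}{1-\sqrt{1-s}},\qquad s\,\Delta\ell\leq-\Lambda_s(\Lv)\leq\alpha\,\Xi.
\end{equation}

Let $U\in\Cs_s$ be an extension of $u$ with $s\geq s_*/2$. The positive constants below do not depend on $U$ or $s$. By \eqref{ballest}, the quantities $\ell$, $m$ and $\Lv$ are uniformly bounded in $B$.

For $q=\theta p$ with $0\leq\theta\leq1$, give $U^q$ the weight $\beta$. On the cone it then equals $e^{\beta\ell_\theta}$, where $\ell_\theta=\theta\ell-(1-\theta)\log|Z_0|^2$. By \eqref{Hexp},
\[
\He_\beta U^q=U^q\Big(m_\theta m_\theta^*+\frac\theta\beta\Lv\Big)\geq0,\qquad m_\theta=\theta m+(1-\theta)(1,0).
\]
By \eqref{neg}, the function $\omega\mapsto\Lambda_s(\omega\omega^*)$ is concave on $\{\omega\cdot Z=1\}$. With \eqref{key} this yields
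\[
\Lambda_s(\He_\beta U^q)\geq U^q\Big(\theta\Big(1-\frac1p\Big)\Xi+(1-\theta)(1-s)\Big).
\]

By Proposition \ref{propT}, $U'=T(g(U))$ is another positive extension of $u$, and $\He_\alpha U'=T'(\He_\beta g(U))$. Now $T'1=1$, and the kernel of $T'$ is at least $c\rho(y)$. Hence $\He_\alpha U'\geq0$, $\He_\alpha U'[V]\leq C$ and $\Lambda_s(\He_\alpha U')\geq c\,d$, where
\[
d=\int_B\rho\,\Xi\,dv\quad\text{in case (1)},\qquad d=1-s\quad\text{in case (2)}.
\]
So $U'\in\Cs_{s+cd/C}$. By the definition of $s_*$,
\begin{equation}\label{gap}
d\leq C(s_*-s).
\end{equation}

Choose extensions $U_k\in\Cs_{s_k}$ with $s_k\to s_*$. In case (2), \eqref{gap} gives $s_*=1$. Then $\nabla\ell_k\to0$ uniformly by \eqref{ballest}, so $u$ is constant.

In case (1), a subsequence of $U_k$ converges uniformly on $\bar B$. By \eqref{gap} and Lemma \ref{rigid}, $u=\kappa k_b^\alpha$ with $\kappa>0$ and $\rho(b)=s_*>0$. Proposition \ref{propT} gives $\kappa^{p-1}=\rho(b)^\gamma$, that is, $\kappa=\rho(b)^\alpha$. \qed

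\section{Compactness of entire solutions}\label{sec4}

From now on we use linear coordinates on $\C^{1+N}$ in which
\[
[Z,Y]=Z_N\bar Y_0+Z_0\bar Y_N-\sum_{j=1}^nZ_j\bar Y_j,
\]
and we restrict weighted functions to the chart $Z=(1,z,w)$. The ball becomes the Siegel domain
\[
\D=\{(z,w)\in\C^n\times\C:\ \rho=2\re w-|z|^2>0\}.
\]
Explicitly, a function $U$ of weight $a$ on $B$ becomes $j^{-a}\,U\big(\frac{\sqrt2z}{1+w},\frac{1-w}{1+w}\big)$, where $j=\frac12|1+w|^2$. The point at infinity corresponds to $e=(0,\dots,0,-1)\in S$.

We write $w=\frac12(|z|^2+\rho-it)$ and $Z=(\xi,\rho)$, with $\xi=(z,t)\in\Hn=\pa\D$. For $Z=(\xi,\rho)$ and $Y=(\eta,\rho')$,
\begin{equation}\label{bracket}
[Z,Y]=\tfrac12(\rho+\rho')+[\xi,\eta],\qquad\re[\xi,\eta]\geq0,\qquad2|[\xi,\eta]|=|\eta^{-1}\xi|^2.
\end{equation}
The formulas for $K$, $T$ and $T'$ keep their form, with $d\sigma$ and $dv$ replaced by constant multiples of Lebesgue measure. Left translations $(\xi,\rho)\mapsto(\xi_0\xi,\rho)$ and dilations $\delta_r(z,w)=(rz,r^2w)$ come from elements of $U(1,N)$.

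After multiplying $u$ by a constant, \eqref{IE} reads $u=K(u^q)$. By a \emph{solution} we mean a positive continuous solution of this equation, with $1<q\leq p$. The bubbles are the translations and scalings of $j^{-\alpha}$. Every solution satisfies
\begin{equation}\label{finite}
\int_{\Hn}(1+|\eta|)^{-4\alpha}u^q\,d\eta<\infty.
\end{equation}

Put $Z^+=(z,w+1)$. Let $j_\xi(Z)=\frac12|[Z,\xi^+]|^2$ be the translate of $j$ by $\xi$. For $\lambda\geq0$ on $\Hn$ define
\[
\Pi_a\lambda(Z)=\int_{\Hn}j_\xi(Z)^{-a}\lambda(\xi)\,d\xi,\qquad Z\in\bar\D.
\]
On $\Hn$ we have $j_\xi(\eta)\approx(1+|\xi^{-1}\eta|)^4$. On any bounded set, the derivatives of $\log j_\xi$ are bounded uniformly in $\xi$. So if $\Psi=\Pi_a\lambda$ is finite, then for all $\xi\in\Hn$ and $|\eta|\leq R$,
\begin{equation}\label{slow}
\Psi(\xi\eta)\geq C_R^{-1}\Psi(\xi),\qquad|\nabla_\eta^k\Psi(\xi\eta)|\leq C_{R,k}\Psi(\xi)\quad(k\geq0).
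\end{equation}

Let $\psi^\#(\xi)$ denote the $C^2$ norm of $\eta\mapsto\psi(\xi\eta)$ on $\{|\eta|\leq1\}$. There is $M_0=M_0(n,\gamma,q)\geq1$ such that
\begin{equation}\label{universal}
(\Psi^q)^\#\leq M_0\Psi^q,\qquad\Pi_\beta(\Psi^q)\leq M_0\Psi^q\qquad\text{on }\Hn,\text{ whenever }\Psi=\Pi_\alpha\lambda.
\end{equation}
The first bound follows from \eqref{slow}. For the second, Minkowski's inequality reduces matters to $\Pi_\beta(j_\xi^{-\alpha q})\leq Cj_\xi^{-\alpha q}$ on $\Hn$. This holds because $\alpha q\leq\beta$ and $4\beta>Q$: split the integral according to which of the two centres is nearer.

We use the following standard local regularity, cf. \cite{Folland}. For some $\e>0$ and all $r\geq0$, $K$ maps compactly supported $C^r$ functions boundedly into $C^{r+\e}_{loc}$. Indeed, its kernel satisfies a local $L^1$ H\"older condition, and $K$ commutes with left translations. Moreover, if $h\geq0$ vanishes on a ball, then on a smaller ball all derivatives of $Kh$ are bounded by constant multiples of $Kh$.

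\begin{lem}\label{compact}
Every locally uniformly bounded sequence of solutions has a subsequence converging locally uniformly to a solution or to $0$. For every solution $u$, some sequence of rescalings $r_k^{2\gamma/(q-1)}u(\xi_k\delta_{r_k}\,\cdot)$ converges locally uniformly to a bounded solution.
\end{lem}

\begin{proof}
By local regularity we may assume $u_k\to u_\infty$ locally uniformly. On a fixed compact set, the part of $K(u_k^q)$ coming from $|\eta|>R$ is constant up to a factor $1+O(1/R)$, uniformly in $k$. Letting $k\to\infty$ and then $R\to\infty$, we get $u_\infty=K(u_\infty^q)+\kappa$ with a constant $\kappa\geq0$. If $\kappa>0$, then $u_\infty\geq\kappa$ and the integral diverges. So $\kappa=0$.

For the second statement we use the doubling argument of \cite{PQS}. Let $h=u^{(q-1)/(2\gamma)}$. For each $k$ there is $\xi_k$ such that $h\leq2h(\xi_k)$ on the ball of radius $k/h(\xi_k)$ about $\xi_k$. Otherwise we could construct a Cauchy sequence along which $h\to\infty$. Take $r_k=1/h(\xi_k)$. The rescaled solutions equal $1$ at the origin, and are at most $2^{2\gamma/(q-1)}$ on the ball of radius $k$. Now apply the first statement.
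\end{proof}

For a solution $u$ and $A\geq1$, put $u_A(\xi)=K(u^q)(z,w+A)$, where $\xi=(z,w)\in\pa\D$. By \eqref{bracket}, $u_A<u$. The function $u_A\circ\delta_{\sqrt A}$ is of the form $\Pi_\alpha\lambda$.

\begin{lem}\label{bounded}
Let $u$ be a bounded solution, and fix $A\geq1$. Then $u\leq C_Au_A$ and $(u^q)^\#\leq Cu^q$. The quotient $(u^q-u_A^q)^\#/u^q$ is bounded, and it tends to $0$ along every sequence $\xi_k$ with $u(\xi_k)\to0$.
\end{lem}

\begin{proof}
Let $\mathcal A$ be $\|u\|_\infty^{q-1}$ times the part of $K$ with $|\eta^{-1}\xi|\leq\e$. Then $u\leq\mathcal Au+C_\e u_1$. By \eqref{slow} we can fix $\e$ so that $\mathcal A1\leq\frac12$ and $\mathcal Au_1\leq\frac12u_1$. Iteration gives $u\leq2C_\e u_1\leq C_Au_A$.

So the functions $v=u(\xi\,\cdot)/u(\xi)$ are locally bounded from above and below, uniformly in $\xi$. They solve $v=u(\xi)^{q-1}K(v^q)$, and hence are bounded in $C^3_{loc}$. By \eqref{slow}, the same bounds hold for $\tilde v=u_A(\xi\,\cdot)/u(\xi)$.

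Suppose that $u(\xi_k)\to0$. For fixed $R$, the region $|\eta|\leq R$ contributes $o(1)$ to the integrals defining $v_k$ and $\tilde v_k$. On compact sets, the remaining parts of both equal one and the same constant, up to a factor $1+O(1/R)$. Since $v_k(0)=1$, both $v_k$ and $\tilde v_k$ tend to $1$ locally uniformly, and therefore in $C^2_{loc}$.
\end{proof}

The next lemma rests on a balancing condition of Kazdan--Warner type.

\begin{lem}\label{isolated}
Let $q=p$. If solutions $u_k$ converge locally uniformly on $\Hn$ to a bubble, then $u_k$ is a bubble for all large $k$.
\end{lem}

\begin{proof}
We may assume that the limit is $j^{-\alpha}$. On $S$ we obtain functions $v_k=K(v_k^p)$ with $v_k\to1$ locally uniformly in $S\setminus\{e\}$. They lie in $L^p(S)$ by \eqref{finite}. Integrating the equation gives $\int v_k=\int v_k^p$, so $\int v_k^p\leq1$ by Jensen's inequality. Hence $v_k^p\to1$ in $L^1(S)$.

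It follows that the weight zero functions
\[
\Theta_k(b)=\rho(b)^\alpha\int_Sk_b^\alpha\,v_k^p\,d\sigma
\]
converge locally uniformly in $B$ to $\rho(b)^\alpha\int_Sk_b^\alpha\,d\sigma$. Since $\rho(b)^N\int_Sk_b^N\,d\sigma=1$, H\"older's inequality shows that this limit has a strict maximum at $0$. So $\Theta_k$ has a critical point $b_k\to0$. After translations and scalings tending to the identity, we may assume $b_k=0$. This means $\int v_k^p\zeta\,d\sigma=0$. Since $K\zeta=\zeta/p$, we also have $\int v_k\zeta\,d\sigma=0$.

Put $\phi_k=v_k-1$ and $h_k=v_k^p-1-p\phi_k\geq0$. Then
\[
(1-pK)\phi_k=Kh_k,\qquad\int_S\phi_k\,\zeta\,d\sigma=\int_Sh_k\,\zeta\,d\sigma=0.
\]
The operator $K$ is compact on $L^1(S)$. By \eqref{eig}, the kernel of $1-pK$ consists of the real linear functions. Thus $\|\phi_k\|_{L^1}\leq C\|h_k\|_{L^1}$. On $\Sigma=\{\re\zeta\cdot\bar e\leq\frac12\}$ we have $h_k\leq o(1)|\phi_k|$. Therefore
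\[
0=\int_Sh_k\re(\zeta\cdot\bar e)\,d\sigma\geq\frac12\|h_k\|_{L^1}-\frac32\int_\Sigma h_k\,d\sigma\geq\Big(\frac12-o(1)\Big)\|h_k\|_{L^1}.
\]
For large $k$ this gives $h_k=0$, and so $v_k=1$.
\end{proof}

\section{Nonexistence: proof of Theorem \ref{thm2}}\label{sec5}

We now take the null vector $V=(0,\dots,0,1)$, which corresponds to $\pa_w$. An extension of a function on $\Hn$ means a continuous function on $\bar\D$ with these boundary values. Left translations preserve $V$ and $\Lambda_s$, while
\begin{equation}\label{dilate}
\Lambda_s\big(\He_\alpha(U\circ\delta_{\sqrt A})\big)=A\,\Lambda_{As}(\He_\alpha U)\circ\delta_{\sqrt A}.
\end{equation}
At $Z=(1,z,w)$, every $\omega\in\C^{1+N}$ satisfies
\[
\Lambda_s(\omega\omega^*)=2\re\big((\omega\cdot Z)\bar\omega_N\big)-\sum_{j=1}^n|\omega_j+\bar z_j\omega_N|^2-(\rho+s)|\omega_N|^2.
\]
Let $X_j=\pa_{z_j}+\bar z_j\pa_w$. These are the left invariant horizontal fields on the level sets of $\rho$. Since $\pa_\rho\ell=\re\ell_w$, formula \eqref{Hexp} gives
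\begin{equation}\label{siegel}
e^{-a\ell}\Lambda_s(\He_ae^{a\ell})=-2\pa_\rho\ell-\sum_j\Big(|X_j\ell|^2+\frac{\Lv[X_j]}a\Big)-(\rho+s)\Big(|\ell_w|^2+\frac{\ell_{w\bar w}}a\Big).
\end{equation}
Hence every $U=e^{\alpha\ell}\in\Cs_s$ satisfies
\begin{equation}\label{horoest}
0\leq-\pa_\rho\ell\leq|\ell_w|\leq\frac2{\rho+s},\qquad
\sum_j\Big(|X_j\ell|^2+\frac{\Lv[X_j]}\alpha\Big)+\frac{\rho+s}\alpha\,\ell_{w\bar w}\leq\frac1{\rho+s}.
\end{equation}
In particular $U$ is nonincreasing in $\rho$, and
\begin{equation}\label{lip}
|\ell(\xi,\rho)-\ell(\eta,\rho)|\leq\frac{C|\eta^{-1}\xi|}{\sqrt{\rho+s}}.
\end{equation}

\begin{lem}\label{commD}
Let $U\in\Cs_s$, $s>0$, be an extension of a solution $u$. Give the function $f=U^q$ on $\D$ the weight $\beta$. Then $Tf$ is a positive extension of $u$, and $\He_\alpha(Tf)=T'(\He_\beta f)\geq0$.
\end{lem}

\begin{proof}
Since $\log f$ is plurisubharmonic, $\He_\beta f\geq0$. Let $\chi_R=\chi(|w|/R)$, where $\chi$ is smooth, nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. By \eqref{horoest}, Proposition \ref{propT} applies to $\chi_Rf$.

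Let $Z$ stay in a bounded set. If $Y=(z',w')$ and $|w'|$ is large, then $|[Z,Y]|\approx|w'|$ and the argument of $\Phi$ is at most $\frac12$. Also $f(\eta,\rho')\leq u(\eta)^q$. With \eqref{finite} it follows that $T(\chi_Rf)\to Tf$ uniformly on bounded sets. Hence $Tf$ is an extension of $K(u^q)=u$.

By \eqref{horoest}, $|m|\leq CR/(1+\rho)$ on $\{|w|\leq2R\}$. The first and second derivatives of $\chi_R$ in the variables $Z_i,\bar Z_i$ are bounded. Hence the matrix $\He_\beta(\chi_Rf)-\chi_R\He_\beta f$ is $O(Rf/(1+\rho))$, and it is supported in $\{R\leq|w|\leq2R\}$. On bounded sets its image under $T'$ is therefore at most
\[
CR^{-2\alpha-1}\int_{|w'|\leq2R}f\,dY\leq CR^{-2\alpha}\int_{|\eta|^2\leq4R}u^q\,d\eta.
\]
This tends to $0$ by \eqref{finite} and dominated convergence. Now let $R\to\infty$ in \eqref{comm} for $\chi_Rf$, using monotone convergence for $T'(\chi_R\He_\beta f)$.
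\end{proof}

We call a positive $C^2$ function $\psi$ on $\Hn$ \emph{$M$-regular} if, on $\Hn$,
\[
\psi^\#\leq M\psi,\qquad\Pi_\beta\psi\leq M\psi,\qquad\Pi_\alpha\psi<\infty.
\]

\begin{lem}\label{extend}
The following hold.
\begin{itemize}
\item[(1)] Let $\psi\geq0$ be $C^2$ and $\lambda>0$ be continuous, with $\psi^\#\leq M\lambda$ and $\Pi_\alpha\lambda<\infty$. Then $K(\psi+\Pi_\beta\lambda)|_{\Hn}$ has a positive extension $E$ with
\[
\He_\alpha E\geq0,\qquad\Lambda_0(\He_\alpha E)\geq c\,\Pi_{\alpha+1}\lambda,\qquad\He_\alpha E[V]\leq C_M\Pi_{\alpha+1}\lambda.
\]
\item[(2)] There are $s_M,c_M>0$ such that, for every $M$-regular $\psi$, the function $K\psi|_{\Hn}$ has an extension $E\in\Cs_{s_M}$ with $\Lambda_{s_M}(\He_\alpha E)\geq c_M\Pi_{\alpha+1}\psi$.
\end{itemize}
\end{lem}

\begin{proof}
Fix a smooth $\varphi\geq0$, supported in the unit ball of $\Hn$, with integral $1$. Then
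\[
\psi+\Pi_\beta\lambda=\int_{\Hn}f_\xi\,d\xi,\qquad f_\xi=\lambda(\xi)j_\xi^{-\beta}+\varphi(\xi^{-1}\,\cdot)\,\psi.
\]
Translate $\xi$ to the origin and pass to the sphere. Then $f_\xi$ becomes $\lambda(\xi)(1+\psi_\xi)$, with $\psi_\xi\geq0$ and $\|\psi_\xi\|_{C^2(S)}\leq CM$. Apply Lemma \ref{seed} and transform back. We obtain an extension $E_\xi$ of $Kf_\xi$ with $0<E_\xi\leq C_M\lambda(\xi)j_\xi^{-\alpha}$ and
\[
\He_\alpha E_\xi\geq0,\qquad\Lambda_0(\He_\alpha E_\xi)\geq c\lambda(\xi)j_\xi^{-\alpha-1},\qquad\He_\alpha E_\xi[V]\leq C_M\lambda(\xi)j_\xi^{-\alpha-1}.
\]
Then $E=\int E_\xi\,d\xi$ satisfies (1).

For (2), put $\lambda=\psi/M$ and $\tilde\psi=\psi-\Pi_\beta\lambda\geq0$. By \eqref{slow}, $\tilde\psi^\#\leq M(M+C)\lambda$. Apply (1) to $\tilde\psi$ and $\lambda$, and take $s_M$ small.
\end{proof}

Let $u$ be a bounded solution, and put
\begin{equation}\label{sstar}
s_*=\sup\{s:\ u\text{ has an extension in }\Cs_s\}.
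\end{equation}
By Lemma \ref{bounded}, \eqref{universal} and \eqref{finite}, $u^q$ is $M$-regular for some $M$. So $s_*>0$ by Lemma \ref{extend}. Constants are not solutions, so \eqref{lip} gives $s_*<\infty$.

\begin{proof}[Proof of Theorem \ref{thm2}]
Suppose that a solution exists. By Lemma \ref{compact} there is a bounded solution $u$. Let $U=e^{\alpha\ell}\in\Cs_s$, $s>0$, be an extension of $u$, and put $\theta=q/p<1$. Then $f=U^q=e^{\beta\theta\ell}$ on $\D$. Since $1/\beta\leq\theta/\alpha$, comparing the terms of \eqref{siegel} gives
\[
f^{-1}\Lambda_{s/\theta}(\He_\beta f)\geq\theta\,U^{-1}\Lambda_s(\He_\alpha U)\geq0.
\]
By Lemma \ref{commD}, $Tf$ is an extension of $u$ in $\Cs_{s/\theta}$. Hence $s_*\geq s_*/\theta$, which contradicts $0<s_*<\infty$.
\end{proof}

\section{Proof of Theorem \ref{thm3}}\label{sec6}

By Lemmas \ref{compact} and \ref{isolated}, it suffices to prove that every bounded solution with $q=p$ is a bubble. Suppose that $u$ is a bounded solution which is not a bubble, and define $s_*\in(0,\infty)$ by \eqref{sstar}. Let $U\in\Cs_s$ be any extension of $u$ with $s\geq s_*/2$. We write
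\[
f=U^p,\qquad U'=Tf,\qquad W=\Pi_{\alpha+1}(u^p),\qquad W_\nu=\Pi_{\alpha+1}\big(u^p\,\mathbf 1_{\{u\geq\nu\}}\big).
\]
All constants below are independent of $U$ and $s$. We shall construct an extension in $\Cs_{s+\e}$ for a fixed $\e>0$. The function $U'$ gives a gain where $u\geq\nu$. A second extension gives a gain where $u<\nu$.

\begin{step}
$\He_\alpha U'[V]\leq C_1W$.
\end{step}

By \eqref{siegel} and \eqref{horoest}, the function $g=\He_\beta f[V]=f(|\ell_w|^2+\ell_{w\bar w}/\beta)$ satisfies
\begin{equation}\label{gest}
0\leq g\leq\frac{-2\pa_\rho f}{\beta(\rho+s)}\leq\frac{4f}{(\rho+s)^2}.
\end{equation}
By Lemma \ref{commD} we have to estimate $T'g(Z)$. Let $Z=(\xi,\rho)$ and $D=1+\rho$. Let $\Omega$ be the set of points $Y=(\eta,\rho')\in\D$ with $|[Z,Y]|\leq1$ or $|[Z,Y]|^2\leq2\rho\rho'$.

Outside $\Omega$, the argument of $\Phi$ is at most $\frac12$, and $|[Z,Y]|\geq\frac12|[Z,\eta^+]|$ by \eqref{bracket}. So this region contributes at most
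\[
C\int_{\Hn}j_\eta(Z)^{-\alpha-1}\int_0^\infty-\pa_{\rho'}f(\eta,\rho')\,d\rho'\,d\eta\leq CW(Z).
\]

In $\Omega$, \eqref{bracket} gives $1+\rho'\approx D$ and $|\eta^{-1}\xi|^2\leq CD$. By \eqref{horoest}, \eqref{lip} and \eqref{gest}, we have $g\leq CD^{-2}f(Z)$ there. Also $\mathbf 1_\Omega\leq CD^{2\beta+2}|[\,\cdot\,,Z^+]|^{-2\beta-2}$, so Proposition \ref{propT}(1) gives $T'\mathbf 1_\Omega(Z)\leq CD^\gamma$. Thus $\Omega$ contributes at most $CD^{\gamma-2}f(Z)$.

Finally, $u(\eta)^p\geq f(\eta,\rho)\geq cf(Z)$ on the set $\{|\eta^{-1}\xi|^2\leq D\}$, which has measure $cD^N$. Hence $W(Z)\geq cD^{N-2\alpha-2}f(Z)=cD^{\gamma-2}f(Z)$. This completes Step 1.

\begin{step}
For every $\nu>0$ there is $c_2>0$ such that $\Lambda_s(\He_\alpha U')\geq c_2W_\nu$.
\end{step}

We claim that there are a compact set $\Sigma\subset\D$ and $c>0$, independent of $U$ and $s$, such that
\begin{equation}\label{core}
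\int_{\xi\Sigma}\Xi\,dY\geq c\qquad\text{whenever }u(\xi)\geq\nu.
\end{equation}
Suppose not, and let $\Sigma$ run through an exhaustion of $\D$. We obtain translates $u_k$ of $u$ with $u_k(0)\geq\nu$, and extensions $U_k\in\Cs_{s_k}$ of $u_k$ with $s_k\in[s_*/2,s_*]$ and $\Xi_k\to0$ in $L^1_{loc}(\D)$. By \eqref{horoest}, a subsequence of $U_k$ converges locally uniformly on $\bar\D$ to a positive function, and we may assume $s_k\to\bar s>0$.

By Lemma \ref{rigid}, the limit is $|[\,\cdot\,,Y]|^{-2\alpha}$ with $[Y,Y]=\bar s|Y_0|^2$. By Lemma \ref{compact}, its restriction to $\Hn$ is a solution. If $Y_0=0$, then $Y$ is a multiple of $V$ and the limit is constant, which is impossible. So $Y/Y_0\in\D$, and $u_k$ converges to a bubble. By Lemma \ref{isolated}, $u$ is a bubble, contrary to our assumption. This proves \eqref{core}.

By Lemma \ref{commD}, \eqref{power} and $\Phi\geq1$,
\[
\Lambda_s(\He_\alpha U')(Z)\geq c\int_\D|[Z,Y]|^{-2\alpha-2}\rho(Y)f(Y)\,\Xi(Y)\,dY.
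\]
For $Y\in\xi\Sigma$ we have $|[Z,Y]|\leq C|[Z,\xi^+]|$ and $\rho(Y)f(Y)\geq c\,u(\xi)^p$. Also $\int\mathbf 1_{\xi\Sigma}(Y)\,d\xi\leq C$. So the right side is at least
\[
c\int_{\Hn}j_\xi(Z)^{-\alpha-1}u(\xi)^p\int_{\xi\Sigma}\Xi\,dY\,d\xi\geq c_2W_\nu(Z).
\]

\begin{step}
There are $\nu,c_3,C_3>0$ and a positive extension $E$ of $u$ such that
\[
\He_\alpha E\geq0,\qquad\Lambda_{s_*+1}(\He_\alpha E)\geq c_3W-C_3W_\nu.
\]
\end{step}

Let $M=3M_0$, with $M_0$ from \eqref{universal}. Fix $A\geq1$ with $As_M\geq s_*+1$. For small $\kappa>0$ put
\[
\psi_2=u^p-u_A^p>0,\qquad\lambda=\kappa\,\psi_2^\#,\qquad\psi_1=u_A^p-\Pi_\beta\lambda.
\]
By Lemma \ref{bounded} and the regularity of $u^p$, we have $\Pi_\beta\lambda\leq C_A\kappa\,u_A^p$ on $\Hn$. By \eqref{slow}, the same kind of bound holds for its derivatives on balls of radius $\sqrt A$. The function $u_A^p\circ\delta_{\sqrt A}$ is $M_0$-regular by \eqref{universal}. Hence we can fix $\kappa$ so small that $\psi_1\geq\frac12u_A^p$ and $\psi_1\circ\delta_{\sqrt A}$ is $M$-regular.

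By Lemma \ref{extend}(2) and \eqref{dilate}, $K\psi_1$ has an extension $E_1\in\Cs_{s_*+1}$ with
\[
\Lambda_{s_*+1}(\He_\alpha E_1)\geq c\,\Pi_{\alpha+1}\psi_1\geq2c_3W.
\]
By Lemma \ref{extend}(1), $K(\psi_2+\Pi_\beta\lambda)$ has a positive extension $E_2$ with $\He_\alpha E_2\geq0$ and
\[
\Lambda_{s_*+1}(\He_\alpha E_2)\geq-C\,\Pi_{\alpha+1}(\psi_2^\#).
\]
The sum $E=E_1+E_2$ extends $K(u^p)=u$. By Lemma \ref{bounded}, there is $\nu>0$ such that $C\psi_2^\#\leq c_3u^p$ on $\{u<\nu\}$. The same lemma gives $C\psi_2^\#\leq C_3u^p$ everywhere. This completes Step 3.

\begin{step}
There is $\e>0$, independent of $U$ and $s$, such that $u$ has an extension in $\Cs_{s+\e}$.
\end{step}

Take $\nu$ from Step 3 and then $c_2$ from Step 2. Choose $\tau\in(0,1)$ with $\tau C_3\leq(1-\tau)c_2$, and $\e\in(0,1]$ with $\e C_1\leq\tau c_3$. The function $U''=(1-\tau)U'+\tau E$ is a positive extension of $u$ with $\He_\alpha U''\geq0$. By Steps 1--3,
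\[
\Lambda_{s+\e}(\He_\alpha U'')\geq(1-\tau)(c_2W_\nu-\e C_1W)+\tau(c_3W-C_3W_\nu)\geq0.
\]
So $U''\in\Cs_{s+\e}$. Taking $s>s_*-\e$ contradicts \eqref{sstar}. This proves Theorem \ref{thm3}. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
We pass to the integral equation by a test function argument, as in \cite{CDM}. The operator $\mathcal L_k$ is real, formally self-adjoint, left invariant and homogeneous of degree $2k$. Its fundamental solution is $a_k|\xi|^{2k-Q}$ with $a_k>0$; see \cite[Section 4]{FL}.

Let $\chi_R=\chi(|\xi|/R)$, with $\chi$ as in Lemma \ref{commD}, and fix an integer $l\geq2kq/(q-1)$. Testing the equation with $\chi_R^l$ gives
\[
\int u^q\chi_R^l\leq CR^{-2k}\int u\,\chi_R^{l/q}.
\]
By H\"older's inequality, $R^{-Q}\int_{|\xi|\leq R}u\leq CR^{-2k/(q-1)}$, which tends to $0$. Testing next with $a_k\chi_R|\xi|^{2k-Q}$ gives
\[
u(0)=a_k\int\chi_R|\xi|^{2k-Q}u^q\,d\xi+O\Big(R^{-Q}\int_{|\xi|\leq2R}u\Big).
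\]
Let $R\to\infty$ and use left invariance. We find that $a_k^{1/(q-1)}u$ solves \eqref{IE} with $\gamma=k$. It is positive because $u\not\equiv0$. Theorems \ref{thm2} and \ref{thm3} complete the proof.
\end{proof}

\end{document}
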